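\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{chngcntr}
\usepackage[colorlinks=true]{hyperref}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{intro-theorem}[intro]{Theorem}
\newtheorem{intro-corollary}[intro]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem*{remark*}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
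\newcommand{\ext}{{\textstyle\bigwedge^{\!*}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Lifting singular covers]{A Hodge Theoretic Obstruction to Lifting Singular Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Van Dobben de Bruyn found smooth projective surfaces in positive characteristic that are not dominated by any smooth proper variety which lifts to characteristic zero. In this paper, we remove the smoothness assumption on the cover. Over every algebraically closed field of positive characteristic, we construct a smooth projective surface that is not the image of any liftable proper scheme, however singular, reducible or non-reduced. The obstruction lies in the \'etale cohomology ring, and for the surfaces we study it is the only obstruction.
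\end{abstract}

\maketitle

\section{Introduction}

For curves, lifting to characteristic zero is always possible after passing to a cover: the normalization of a projective curve is smooth, and its deformations are unobstructed. In higher dimension there are smooth projective varieties that do not lift \cite{Serre}, but Serre's examples are quotients of complete intersections, so they too are covered by liftable varieties. This raised the question of whether every smooth projective variety is the image of one that lifts.

For smooth covers the answer is negative, by a theorem of van Dobben de Bruyn \cite[Thm.~1]{vDdB}: if $C$ is a supersingular curve of genus at least $2$, then a sufficiently general divisor in $C^3$ is not dominated by any liftable smooth proper variety. Other obstructions to lifting a smooth variety have since been found in its fundamental group \cite{ESS} and in its cohomology ring \cite{HZ}. In this paper, we answer the question for covers with arbitrary singularities, a case which to our knowledge was open. Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and varieties are integral.

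We now fix the terminology. A proper $k$-scheme $Y$ is \emph{liftable} if there are a Noetherian local ring $R$ in which $p$ is not nilpotent, with residue field $k'\supseteq k$, and a proper flat $R$-scheme with closed fiber $Y_{k'}$. A \emph{liftable cover} of $X$ is a surjective $k$-morphism $Y\to X$ from a liftable proper scheme. No condition is imposed on the dimension or the singularities of $Y$, nor on the ramification of $R$.

Singular schemes are often much easier to lift than smooth ones (see \cite{LS} for the birational side of this phenomenon):
\begin{itemize}
\item Every projective variety is birational to a hypersurface, and is an irreducible component of a complete intersection. Both of these lift.
\item The proof in \cite{vDdB} shows that a fibration of $Y$ over a curve of genus at least $2$ lifts along with $Y$, up to Frobenius. This fails for singular $Y$, already for nodal curves (Example~\ref{ex-nodal}).
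\end{itemize}
The main result says that this additional freedom is still not enough.

\begin{intro-theorem}\label{thm-main}
There is a smooth projective surface $X$ over $k$ that has no liftable cover. Moreover, given $n\geq1$, one can choose $X$ so that it lifts to the ring $W_n(k)$ of Witt vectors of length $n$.
\end{intro-theorem}

The phenomenon then appears above every variety that is not a curve or a point.

\begin{intro-corollary}\label{cor-all}
Let $V$ be a projective variety over $k$ with $\dim V\geq2$. Then there is a finite surjective morphism of varieties $V'\to V$ such that $V'$ has no liftable cover. In particular, no finite cover or alteration of $V$ that factors through $V'$ is liftable.
\end{intro-corollary}

We next describe the obstruction. Fix a prime $\ell\neq p$ and a field embedding $\QQ_\ell\subseteq\CC$, and write
\[
H^*(S)=H^*_{\text{\'et}}(S,\QQ_\ell)\otimes_{\QQ_\ell}\CC .
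\]
On a complex projective manifold, evaluating holomorphic forms at a point gives a homomorphism from the cohomology ring to an exterior algebra. A liftable cover forces such homomorphisms to exist in characteristic $p$.

\begin{intro-theorem}\label{thm-obstruction}
Let $X$ be a smooth projective variety over $k$ that has a liftable cover. Let $g\geq1$, and let $w_1,\dots,w_{2g-1}\in H^1(X)$ be classes with non-zero product. Then there is a homomorphism of graded $\CC$-algebras
\[
\varepsilon\colon H^*(X)\to\ext\CC^g
\]
such that $\varepsilon(w_1),\dots,\varepsilon(w_{2g-1})$ span $\CC^g$.
\end{intro-theorem}

We apply this with $g=2$ to branched covers of $E\times E$, where $E$ is an elliptic curve over $k$. Consider the elliptic fibrations
\[
\phi_\infty(x,y)=y,\qquad \phi_\lambda(x,y)=x+\lambda(y)\quad\text{for }\lambda\in\End(E).
\]
Call a finite set $\Lambda\subseteq\End(E)$ \emph{admissible} if it contains $0$ and $1$, and the difference of any two distinct elements is separable. For such a set, we let $X_\Lambda\to E\times E$ be a smooth abelian cover branched along general fibers of the maps $\phi_\lambda$ with $\lambda\in\Lambda\cup\{\infty\}$; the precise construction is in \S\ref{subsec-surfaces}. For these surfaces the obstruction gives a complete answer.

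\begin{intro-theorem}\label{thm-dichotomy}
Let $\Lambda\subseteq\End(E)$ be admissible. The following are equivalent:
\begin{enumerate}
\item $X_\Lambda$ is liftable.
\item $X_\Lambda$ has a liftable cover.
\item The elements of $\Lambda$ commute with each other.
\end{enumerate}
\end{intro-theorem}

Theorem~\ref{thm-main} follows by taking $E$ supersingular. The surfaces $X_\Lambda$ also give a short proof of the existence statement of \cite{vDdB}, including its version for rational maps (Remark~\ref{rmk-rational}).

\begin{remark*}
The idea of combining maps to curves of genus at least $2$ with supersingular endomorphisms is due to van Dobben de Bruyn \cite{vDdB}. Recording endomorphisms in a cohomology ring through their graphs goes back to Voisin \cite{Voisin}. Hu and Zhang \cite{HZ} do this for five curves in the square of a supersingular elliptic curve, using blow-ups, and obtain a cohomology ring with no $\QQ$-form. That property need not pass to a larger ring, so it does not by itself obstruct covers. Our use of holomorphic forms is a pointwise version of the Castelnuovo--de Franchis method, as developed by Catanese \cite{Catanese}.
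\end{remark*}

\begin{remark*}
As in \cite{vDdB} and \cite{HZ}, liftings are algebraic; we make no claim about formal liftings that cannot be algebraized. We also do not know whether Theorem~\ref{thm-main} holds with $X$ simply connected.
\end{remark*}

\medskip

\noindent\textbf{Plan of the paper.} Section~\ref{sec-prelim} recalls what we need about specialization in \'etale cohomology, holomorphic forms, and endomorphisms of elliptic curves. Section~\ref{sec-main} contains the proofs. Theorem~\ref{thm-obstruction} is proved in \S\ref{subsec-obstruction} and applied to covers of $E\times E$ in \S\ref{subsec-pencils}. Theorem~\ref{thm-dichotomy}, Theorem~\ref{thm-main} and Corollary~\ref{cor-all} are proved in \S\ref{subsec-surfaces}. Section~\ref{sec-ex} gives an explicit surface and some consequences.

\section{Preliminaries}\label{sec-prelim}

\subsection{Specialization and traces}\label{subsec-trace}
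We choose compatible $\ell$-power roots of unity and omit Tate twists.

Let $S$ be a projective scheme of pure dimension $d$ over an algebraically closed field in which $\ell$ is invertible. Let $S_i$ be its reduced irreducible components, with multiplicities $m_i$. Restriction identifies $H^{2d}(S)$ with $\bigoplus_iH^{2d}(S_i)$, and each summand is one-dimensional. The trace map is
\[
\Tr_S\colon H^{2d}(S)\to\CC,\qquad \Tr_S(\gamma)=\sum_im_i\Tr_{S_i}(\gamma|_{S_i}).
\]
It sends a product of $d$ first Chern classes to the corresponding intersection number \cite[Cycle, \S2.3]{SGA45}. If $S_i'\to S_i$ is a birational morphism of projective varieties, then $H^{2d}(S_i)\to H^{2d}(S_i')$ is an isomorphism.

Now let $R$ be a complete discrete valuation ring with residue field $k$. Let $\pi\colon\cY\to\Spec R$ be projective and flat, with fibers of pure dimension $d$. Write $Y$ for the closed fiber and $Y_{\bar\eta}$ for a geometric generic fiber. By proper base change, restriction $H^*(\cY)\to H^*(Y)$ is an isomorphism. This defines the \emph{specialization map}
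\[
\spe\colon H^*(Y)\cong H^*(\cY)\to H^*(Y_{\bar\eta}),
\]
a homomorphism of graded algebras. When $Y$ is singular it need not be injective or surjective, but it is always compatible with traces.

\begin{lemma}\label{lem-trace}
In the notation above, $\Tr_{Y_{\bar\eta}}\circ\spe=\Tr_Y$.
\end{lemma}
\begin{proof}
Since $\pi$ is flat of relative dimension $d$, there is a trace morphism $R^{2d}\pi_*\QQ_\ell(d)\to\QQ_\ell$ whose formation commutes with base change \cite[XVIII, Thm.~2.9]{SGA4}. No smoothness or reducedness is needed for this. Its stalks at the two geometric points are the traces of the two fibers, and a morphism of sheaves commutes with the specialization maps between stalks.
\end{proof}

\subsection{Evaluation of forms}\label{subsec-forms}
Let $Z$ be a complex projective manifold. The Hodge decomposition is compatible with cup products. Hence $\bigoplus_{j>0}H^{i,j}(Z)$ is an ideal of $H^*(Z,\CC)$, and the quotient is the algebra $\bigoplus_iH^0(Z,\Omega_Z^i)$ of holomorphic forms. Evaluating at a point $z\in Z$, we obtain a homomorphism of graded $\CC$-algebras
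\[
e_z\colon H^*(Z,\CC)\to\ext(T_z^*Z)^{1,0}.
\]
In the same way, the ideal $\bigoplus_{i>0}H^{i,j}(Z)$ and antiholomorphic forms give a homomorphism of graded $\CC$-algebras
\[
e_z'\colon H^*(Z,\CC)\to\ext(T_z^*Z)^{0,1}.
\]

\subsection{Endomorphisms of elliptic curves}\label{subsec-elliptic}
Let $E$ be an elliptic curve over $k$. The action on the tangent space at the origin gives a ring homomorphism $d\colon\End(E)\to k$, and $\lambda$ is separable if and only if $d\lambda\neq0$. The map $\lambda\mapsto\lambda^*$ from $\End(E)$ to the endomorphisms of $H^1(E)$ is additive, and $\lambda^*$ is invertible whenever $\lambda\neq0$. We need two standard facts about lifting endomorphisms.

\begin{lemma}\label{lem-Deuring}
Let $\Lambda\subseteq\End(E)$ be a set of commuting endomorphisms. Then there are a complete discrete valuation ring $R$ of characteristic zero with residue field $k$, and an elliptic curve over $R$ lifting $E$, to which every element of $\Lambda$ lifts.
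\end{lemma}
\begin{proof}
The ring generated by $\Lambda$ is either $\ZZ$ or an order in an imaginary quadratic field. In the first case, take any lifting of $E$ to $W(k)$. In the second case the ring has the form $\ZZ[\theta]$. Deuring's lifting theorem \cite[Ch.~13, Thm.~14]{Lang} says that $(E,\theta)$ is the reduction of an elliptic curve with an endomorphism over a number field, at a place of good reduction. Extending the local ring of this place gives $R$.
\end{proof}

\begin{lemma}\label{lem-supersingular}
Let $E$ be supersingular and let $n\geq1$. Then there is an admissible set $\Lambda=\{0,1,\lambda,\mu\}$ with $\lambda\mu\neq\mu\lambda$, and an elliptic curve over $W_n(k)$ lifting $E$ to which $\lambda$ and $\mu$ lift.
\end{lemma}
\begin{proof}
The ring $\End(E)$ is a maximal order in the quaternion algebra over $\QQ$ ramified at $p$ and $\infty$ \cite{Deuring}. Thus $\End(E)/p$ is a finite local ring with residue field $\FF_{p^2}$, and so the image of $d$ is $\FF_{p^2}$. Choose $\lambda$ with $d\lambda\notin\FF_p$. Since $\lambda\notin\ZZ$, there is $\nu\in\End(E)$ that does not commute with $\lambda$. For $N\geq1$, put
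\[
\mu=1+\lambda+p^N\nu .
\]
Then $\lambda\mu\neq\mu\lambda$. The images of $0,1,\lambda,\mu$ under $d$ are $0,1,d\lambda,1+d\lambda$. These are distinct, so $\Lambda$ is admissible.

The ring $\ZZ_p[\lambda]$ is the ring of integers of the unramified quadratic extension of $\QQ_p$. The formal group of $E$ is a formal module of height one over this ring, so it has a canonical lifting to $W(k)$ together with the action \cite[Prop.~2.1]{Gross}. By the Serre--Tate theorem \cite[Thm.~1.2.1]{Katz}, the pair $(E,\lambda)$ lifts to $W_n(k)$. Finally, given a lifting of $E$ to $W_n(k)$, every endomorphism lifts after multiplication by a sufficiently high power of $p$ \cite[Lem.~1.1.3]{Katz}. Hence $\mu$ lifts for $N\gg0$.
\end{proof}

\section{Main Results}\label{sec-main}

We first show that a liftable cover of $X$ embeds the cohomology ring of $X$ in that of a complex projective manifold. This embedding is not known to respect any rational structure or any algebraic classes, so only the multiplication can be used. For the surfaces $X_\Lambda$, the multiplication alone produces a line in $H^1(E)$ that is stable under $\Lambda$, just as the Hodge filtration of a lifting of $E$ would be.

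\subsection{The obstruction}\label{subsec-obstruction}
In the next proof, injectivity is tested in top degree using Poincar\'e duality. This is a familiar device; it is used in a similar way in \cite[\S9]{Scholze}.

\begin{proposition}\label{prop-embedding}
Let $X$ be a smooth projective variety over $k$ that has a liftable cover. Then there are a complex projective manifold $Z$ and an injective homomorphism of graded $\CC$-algebras
\[
\rho\colon H^*(X)\to H^*(Z,\CC).
\]
\end{proposition}
\begin{proof}
Let $f\colon Y\to X$ be a liftable cover, and let $\cY\to\Spec R$ be a lifting of $Y$.

We first simplify $R$. Choose a prime ideal $\mathfrak q\subset R$ not containing $p$. Then $R/\mathfrak q$ is a Noetherian local domain of characteristic zero, and it is not a field. It is therefore dominated by a discrete valuation ring \cite[Prop.~7.1.7]{EGA2}, which we may enlarge to be complete with algebraically closed residue field. We base change $\cY$ to this ring. Extension of the algebraically closed ground field changes neither $H^*(X)$ nor the surjectivity of $f$. So we may assume that $R$ is a complete discrete valuation ring of characteristic zero with residue field $k$.

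Next we simplify $\cY$. By flatness, all of its irreducible components dominate $\Spec R$. As $X$ is irreducible, the closed fiber of one of them maps onto $X$. We give this component its reduced structure and apply Chow's lemma. Thus we may assume that $\cY$ is integral, projective and flat over $R$, and that $f\colon Y\to X$ is still surjective. Both fibers of $\cY$ now have pure dimension $d$, for some $d\geq r=\dim X$.

Let $L$ be an ample line bundle on $X$ and $M$ an ample line bundle on $Y$, and put
\[
\gamma=f^*\bigl(c_1(L)^r\bigr)\cdot c_1(M)^{d-r}\in H^{2d}(Y).
\]
Since $f^*L$ and $M$ are nef, every component of $Y$ contributes a non-negative number to $\Tr_Y(\gamma)$. A component that maps onto $X$ contributes a positive number, namely its multiplicity times $(L^r)$ times the $M$-degree of its generic fiber over $X$. Hence $\Tr_Y(\gamma)>0$, and Lemma~\ref{lem-trace} gives $\spe(\gamma)\neq0$. Note that $f^*L$ is not required to lift to $\cY$.

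It follows that $\spe(\gamma)$ is non-zero on some reduced irreducible component of $Y_{\bar\eta}$. Let $Z$ be a projective resolution of singularities of this component, and let $h\colon Z\to Y_{\bar\eta}$ be the induced map. Then $h^*\spe(\gamma)\neq0$. Consider the homomorphism of graded algebras
\[
\rho=h^*\circ\spe\circ f^*\colon H^*(X)\to H^*(Z).
\]
The class $h^*\spe(\gamma)$ is a multiple of $\rho(c_1(L)^r)$, so $\rho(c_1(L)^r)\neq0$. If $u\in H^i(X)$ is non-zero, then Poincar\'e duality on $X$ gives $v\in H^{2r-i}(X)$ with $uv=c_1(L)^r$, and therefore $\rho(u)\neq0$. This shows that $\rho$ is injective.

Finally, $Z$ is defined over a countable algebraically closed field of characteristic zero, which we embed in $\CC$. By invariance under extension of algebraically closed fields and Artin's comparison theorem, $H^*(Z)$ is isomorphic as a graded algebra to the singular cohomology of the resulting complex manifold with coefficients in $\CC$.
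\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-obstruction}]
Take $\rho$ as in Proposition~\ref{prop-embedding}, and write $\rho(w_i)=\alpha_i+\beta_i$ with $\alpha_i\in H^{1,0}(Z)$ and $\beta_i\in H^{0,1}(Z)$. The product of the classes $\rho(w_i)$ is non-zero. Expanding it, we find a partition $\{1,\dots,2g-1\}=I\sqcup J$ with
\[
\prod_{i\in I}\alpha_i\cdot\prod_{j\in J}\beta_j\neq0 .
\]
One of $I$ and $J$ has at least $g$ elements.

Suppose that $|I|\geq g$. The holomorphic form $\bigwedge_{i\in I}\alpha_i$ is non-zero, so it does not vanish at some point $z\in Z$. The covectors $e_z(\rho(w_i))=\alpha_i(z)$, for $i\in I$, are then linearly independent. Choose a linear map $q\colon(T_z^*Z)^{1,0}\to\CC^g$ that sends $g$ of them to a basis, and set
\[
\varepsilon=(\ext q)\circ e_z\circ\rho .
\]
If $|J|\geq g$, the same argument applies with the forms $\beta_j$ and the homomorphism $e_z'$.
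\end{proof}

\subsection{Fibrations over curves}\label{subsec-pencils}
We now take $g=2$. Curves of genus at least $2$ enter only through the following observation.

\begin{lemma}\label{lem-curve}
Let $C$ be a smooth projective curve of genus at least $2$. Then every homomorphism of graded algebras $H^*(C)\to\ext\CC^2$ vanishes on $H^2(C)$.
\end{lemma}
\begin{proof}
Since $\dim H^1(C)\geq4$, some non-zero $u\in H^1(C)$ maps to zero. By Poincar\'e duality, $H^2(C)=u\cdot H^1(C)$.
\end{proof}

Let $E$ be an elliptic curve over $k$ and put $A=E\times E$. Fix a generator $\omega$ of $H^2(E)$. For $\lambda\in\End(E)\cup\{\infty\}$, let $\omega_\lambda=\phi_\lambda^*\omega\in H^2(A)$.

\begin{lemma}\label{lem-line}
Let $\Lambda\subseteq\End(E)$ be a set containing $0$ and $1$. Suppose that there is a surjective homomorphism of graded algebras $\delta\colon H^*(A)\to\ext\CC^2$ with
\[
\delta(\omega_\lambda)=0\quad\text{for all }\lambda\in\Lambda\cup\{\infty\}.
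\]
Then the elements of $\Lambda$ commute.
\end{lemma}
\begin{proof}
The maps $\phi_0$ and $\phi_\infty$ are the two projections, so
\[
H^1(A)=\phi_0^*H^1(E)\oplus\phi_\infty^*H^1(E).
\]
For $u\in H^1(E)$ and $\lambda\in\End(E)$, we have $\phi_\lambda^*u=\phi_0^*u+\phi_\infty^*\lambda^*u$. Consider the linear maps
\[
P=\delta\circ\phi_0^*,\qquad Q=\delta\circ\phi_\infty^*
\]
from $H^1(E)$ to $\CC^2$. Since $\omega$ is the product of a basis of $H^1(E)$, the hypothesis says that $Q$ and all the maps $P+Q\lambda^*$, for $\lambda\in\Lambda$, have rank at most one.

In particular $P$ and $Q$ have rank at most one. Their images span $\CC^2$, because $\delta$ is surjective. So there are a basis $b_1,b_2$ of $\CC^2$ and non-zero linear forms $\sigma,\tau$ on $H^1(E)$ with $P(u)=\sigma(u)b_1$ and $Q(u)=\tau(u)b_2$. Then
\[
(P+Q\lambda^*)(u)=\sigma(u)b_1+\tau(\lambda^*u)b_2,
\]
and this map has rank at most one if and only if $\tau\circ\lambda^*$ is a multiple of $\sigma$. Taking $\lambda=1$ shows that $\ker\sigma=\ker\tau$. Call this line $F\subset H^1(E)$. For arbitrary $\lambda\in\Lambda$, we now get $\lambda^*F\subseteq F$.

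If $\lambda,\mu\in\Lambda$, then $\lambda^*$ and $\mu^*$ act on $F$ by scalars. Hence $(\lambda\mu-\mu\lambda)^*$ vanishes on $F$. A non-zero endomorphism of $E$ acts invertibly on $H^1(E)$, so $\lambda\mu=\mu\lambda$.
\end{proof}

Combining the two lemmas with the obstruction gives the following.

\begin{proposition}\label{prop-commute}
Let $a\colon X\to A$ be a surjective morphism from a smooth projective variety, and let $\Lambda\subseteq\End(E)$ contain $0$ and $1$. Assume that, for every $\lambda\in\Lambda\cup\{\infty\}$, the map $\phi_\lambda\circ a$ factors through a smooth projective curve $C_\lambda$ of genus at least $2$. If $X$ has a liftable cover, then the elements of $\Lambda$ commute.
\end{proposition}
\begin{proof}
Pullback along a surjective morphism of smooth projective varieties is injective, and $H^*(A)=\ext H^1(A)$. So the pullbacks of three linearly independent classes in $H^1(A)$ have non-zero product in $H^*(X)$. By Theorem~\ref{thm-obstruction}, there is a homomorphism of graded algebras $\varepsilon\colon H^*(X)\to\ext\CC^2$ such that $\delta=\varepsilon\circ a^*$ is surjective.

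The class $a^*\omega_\lambda$ lies in the image of $H^2(C_\lambda)$. Applying Lemma~\ref{lem-curve} to the composition
\[
H^*(C_\lambda)\to H^*(X)\xrightarrow{\ \varepsilon\ }\ext\CC^2,
\]
we get $\delta(\omega_\lambda)=0$ for all $\lambda\in\Lambda\cup\{\infty\}$. We conclude by Lemma~\ref{lem-line}.
\end{proof}

\subsection{The surfaces}\label{subsec-surfaces}
Let $\Lambda\subseteq\End(E)$ be admissible, and put $\Lambda^+=\Lambda\cup\{\infty\}$. Fix an integer $m\geq2$ prime to $p$.

Admissibility implies that $(\phi_\lambda,\phi_\mu)\colon A\to E\times E$ is finite and \'etale for all distinct $\lambda,\mu\in\Lambda^+$. For each $\lambda\in\Lambda^+$, we choose a set $B_\lambda\subset E$ of $m$ distinct points, and put $D_\lambda=\phi_\lambda^{-1}(B_\lambda)$. These divisors are smooth, and any two of them meet transversally in finitely many points. We choose the sets $B_\lambda$ one at a time, each avoiding the images under $\phi_\lambda$ of the intersection points of the earlier divisors. Then no three of the $D_\lambda$ meet.

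The group $\Pic^0(E)$ is divisible, so $B_\lambda$ is the zero divisor of a section $s_\lambda$ of $M_\lambda^{\otimes m}$ for some line bundle $M_\lambda$ of degree one. Let $C_\lambda\to E$ be the cyclic cover obtained by taking an $m$-th root of $s_\lambda$. It is smooth and connected, and its genus is $1+m(m-1)/2\geq2$. We define
\begin{equation}\label{eq-surface}
X_\Lambda=A\times_{\prod_{\lambda\in\Lambda^+}E}\ \prod_{\lambda\in\Lambda^+}C_\lambda,
\end{equation}
where $A$ maps to the product by $(\phi_\lambda)_{\lambda\in\Lambda^+}$. Everything below holds for any choice of $m$, $B_\lambda$, $M_\lambda$ and $s_\lambda$ as above.

\begin{lemma}\label{lem-smooth}
The scheme $X_\Lambda$ is a smooth connected projective surface, and the projection $a\colon X_\Lambda\to A$ is finite and surjective.
\end{lemma}
\begin{proof}
The map $a$ is finite and flat, and it is the quotient by the group $G=\prod_{\lambda\in\Lambda^+}G_\lambda$, where $G_\lambda\cong\ZZ/m$ is the Galois group of $C_\lambda\to E$. \'Etale locally on $A$, it is a disjoint union of covers obtained by extracting $m$-th roots of at most two members of a system of local coordinates. Hence $X_\Lambda$ is smooth.

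Every connected component of $X_\Lambda$ maps onto $A$, so $G$ permutes the components transitively. Moreover, each component contains a point over $D_\lambda$, and such a point is fixed by $G_\lambda$. Thus each component is stable under every $G_\lambda$, and there is only one component.
\end{proof}

\begin{lemma}\label{lem-lift}
Let $R$ be a complete Noetherian local ring with residue field $k$, and let $\cE$ be an elliptic curve over $R$ lifting $E$. If every element of $\Lambda$ lifts to $\cE$, then $X_\Lambda$ lifts to a projective flat $R$-scheme.
\end{lemma}
\begin{proof}
Write $M_\lambda=\cO_E(x_\lambda)$. The point $x_\lambda$ lifts to a section of $\cE$, so $M_\lambda$ lifts to a line bundle $\cM_\lambda$. Since $H^1(E,M_\lambda^{\otimes m})=0$, the section $s_\lambda$ lifts to $\cM_\lambda^{\otimes m}$. Taking its $m$-th root gives a finite flat cover $\cC_\lambda\to\cE$ lifting $C_\lambda\to E$. The maps $\phi_\lambda$ lift by assumption, so we can form the fiber product \eqref{eq-surface} over $R$. It is finite and flat over $\cE\times_R\cE$, and its closed fiber is $X_\Lambda$.
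\end{proof}

We can now prove the remaining statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm-dichotomy}]
The implication (1)$\Rightarrow$(2) is given by the identity map. By construction, $\phi_\lambda\circ a$ factors through $C_\lambda$ for every $\lambda\in\Lambda^+$, so (2)$\Rightarrow$(3) follows from Lemma~\ref{lem-smooth} and Proposition~\ref{prop-commute}. Finally, (3)$\Rightarrow$(1) follows from Lemma~\ref{lem-Deuring} and Lemma~\ref{lem-lift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Supersingular elliptic curves exist in every positive characteristic. Let $E$ be one, take $\Lambda$ as in Lemma~\ref{lem-supersingular}, and put $X=X_\Lambda$. This surface has no liftable cover by Theorem~\ref{thm-dichotomy}, and it lifts to $W_n(k)$ by Lemma~\ref{lem-lift}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-all}]
Let $r=\dim V$, and let $X$ be as in Theorem~\ref{thm-main}. Choose finite surjective morphisms $V\to\PP^r$ and $X\times\PP^{r-2}\to\PP^r$. Let $V'$ be a reduced irreducible component of their fiber product that dominates $\PP^r$. Then $V'$ is finite and surjective over both $V$ and $X\times\PP^{r-2}$. In particular it maps onto $X$, so a liftable cover of $V'$ would be a liftable cover of $X$.
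\end{proof}

\begin{remark}\label{rmk-rational}
If $Y$ is a smooth proper variety, then every rational map $Y\dashrightarrow X_\Lambda$ is a morphism. Indeed, its composition with $a$ is a morphism by Weil's extension theorem for maps to abelian varieties. The closure of the graph in $Y\times_AX_\Lambda$ is then finite and birational over $Y$, hence isomorphic to $Y$. So, when the elements of $\Lambda$ do not commute, $X_\Lambda$ is not even rationally dominated by a liftable smooth proper variety. This is the property established in \cite[Thm.~1]{vDdB} for divisors in $C^3$. For singular $Y$ one cannot allow rational maps, since $X_\Lambda$ is birational to a surface in $\PP^3$.
\end{remark}

\section{Examples}\label{sec-ex}

\subsection{An explicit surface}
A non-commuting admissible set has at least four elements, so the construction needs at least five fibrations. For half of the primes, such a set is easy to write down.

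\begin{example}
Let $p\equiv3\pmod4$, and let $E$ be the curve $y^2=x^3-x$. It has the automorphism $\iota(x,y)=(-x,\sqrt{-1}\,y)$ and the Frobenius endomorphism $\pi(x,y)=(x^p,y^p)$. These satisfy $\pi\iota=-\iota\pi$. Since $(d\iota)^2=-1$ and $d\pi=0$, the set
\[
\Lambda=\{0,\ 1,\ \iota,\ 1+\iota+\pi\}
\]
is admissible, and its elements do not commute. Taking $m=2$, we obtain a $(\ZZ/2)^5$-cover of $E\times E$, with maps to five curves of genus $2$, that has no liftable cover. It is a double cover of the surface $X_{\{0,1,\iota\}}$, which is liftable by Theorem~\ref{thm-dichotomy}.
\end{example}

\subsection{Examples with singular covers}
The first example shows why the method of lifting fibrations does not extend to singular covers. The second is a consequence of Theorem~\ref{thm-main} whose proof uses non-reduced covers, even when the subvariety in question is smooth.

\begin{example}\label{ex-nodal}
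Let $Y=C\cup C'$ be the union of two smooth curves of genus $2$ meeting in one node. Contracting $C'$ gives a morphism $Y\to C$ with connected fibers. The geometric generic fiber of the universal deformation of $Y$ over $W(k)$ is the generic curve of genus $4$ in characteristic zero. Its Jacobian is simple, so it has no non-constant map to a curve of genus $2$. Hence $Y\to C$ does not extend to this lifting, even after composing with a power of Frobenius.
\end{example}

\begin{example}[Set-theoretic complete intersections]
Let $X$ be as in Theorem~\ref{thm-main}, and let $T$ be a smooth projective toric variety over $k$. Suppose that $Y_0\subseteq T$ is a reduced closed subscheme of pure codimension $c$ that is, as a set, the intersection of $c$ effective divisors. The divisors need not be ample. We claim that there is no surjective morphism $Y_0\to X$.

Let $Y$ be the scheme-theoretic intersection of the divisors. The variety $T$ and its line bundles are defined over $W(k)$, and all sections lift, because they are linear combinations of monomials. The lifted equations, together with $p$, form a regular sequence at every point of $Y$. So they define a flat lifting of $Y$ over $W(k)$.

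For $e\gg0$, the relative Frobenius morphism $Y\to Y^{(p^e)}$ factors through $Y_0^{(p^e)}$. A surjection $Y_0\to X$ would therefore give a liftable cover $Y\to X^{(p^e)}$. Since $k$ is perfect, $X^{(p^e)}$ is the base change of $X$ along an automorphism of $k$. Undoing this base change gives a liftable cover of $X$, which is a contradiction.
\end{example}

\end{document}
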